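\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\title[The complexity of uniform and coarse classification]{The complexity of classifying separable Banach spaces up to uniform homeomorphism and coarse equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\U}{\mathcal U}
\newcommand{\A}{\mathcal A}
\newcommand{\bb}{\mathbf b}
\newcommand{\bn}{\mathbf n}
\newcommand{\bl}{\boldsymbol\ell}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\suc}{succ}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
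\newtheorem{defi}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}

\begin{document}

\begin{abstract}
It is shown that uniform homeomorphism between separable Banach spaces is a complete analytic equivalence relation, which solves a problem of Ferenczi, Louveau and Rosendal. The same holds for (1) coarse equivalence, (2) uniform homeomorphism of unit balls or of unit spheres, and (3) coarse or uniform biembeddability, while (4) coarse and uniform embeddability are complete analytic quasiorders. One reduction serves for all these relations, and its values are spanned by subsequences of an unconditional basis of a single reflexive space. As an application, quasi-isometry between countable graphs is complete analytic.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

How hard it is to classify a family of objects depends on when two of them are declared to be the same, and one may hope that the task becomes easier as more structure is forgotten. Separable Banach spaces are a good test of this hope. They can be compared as linear spaces, as metric spaces, as uniform spaces, through their large scale geometry, or merely as topological spaces. At the last of these levels nothing is left to classify, since by Kadec's theorem \cite{kadec} all separable infinite-dimensional Banach spaces are homeomorphic. The difficulty of the other levels is measured by the following notion from descriptive set theory.

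\begin{defi}
Let $R$ and $R'$ be binary relations on standard Borel spaces $P$ and $P'$. Then $R$ is {\em Borel reducible} to $R'$ if some Borel map $\phi\colon P\to P'$ satisfies
$$
\xi\,R\,\eta\iff \phi(\xi)\,R'\,\phi(\eta)\qquad(\xi,\eta\in P).
$$
An analytic equivalence relation is {\em complete} if all analytic equivalence relations are Borel reducible to it. Complete analytic quasiorders are defined likewise.
\end{defi}

Ferenczi, Louveau and Rosendal \cite{flr} proved that linear isomorphism and Lipschitz isomorphism between separable Banach spaces are complete. They also proved that uniform homeomorphism between complete separable metric spaces is complete, and asked whether this remains true for Banach spaces \cite[Problem 23]{flr}. Gao, Jackson and Sar\i\ \cite{gjs} took up the problem and reduced the complete $K_\sigma$ equivalence relation to uniform homeomorphism. This is the best earlier lower bound that we know of, and it lies low among the Borel equivalence relations. Their proof rests on Ribe's theorem \cite{ribe1} that the finite-dimensional structure of a space is a uniform invariant, and they showed that this invariant can give no more.

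We shall prove that uniform homeomorphism is complete, and that the complexity stays maximal when the relation is weakened much further. It does not drop if one only asks that each of two spaces embed coarsely into the other, or that the unit ball of each embed uniformly into the other.

\section{Notation and the standard Borel space of separable Banach spaces}

We write $\om=\{0,1,2,\ldots\}$ and $2=\{0,1\}$, and refer to \cite{kechris} for descriptive set theory. Banach spaces are real, and $B_X$ is the closed unit ball of $X$. The symbol $\avg$ denotes the average over a finite set. In a graph, $d$ is the path metric and $\sim$ is adjacency.

For a map $f$ between metric spaces and $t>0$, put
$$
\mu_f(t)=\sup_{d(x,y)\leq t}d(f(x),f(y)),\qquad
\rho_f(t)=\inf_{d(x,y)\geq t}d(f(x),f(y)).
$$
\begin{defi}
The map $f$ is
\begin{itemize}
\item a {\em uniform embedding} if $\lim_{t\to0}\mu_f(t)=0$ and $\rho_f(t)>0$ for all $t>0$,
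\item a {\em coarse embedding} if $\mu_f(t)<\infty$ for all $t$ and $\lim_{t\to\infty}\rho_f(t)=\infty$,
\item a {\em quasi-isometric embedding} if, for some $K$ and all $t$, $\mu_f(t)\leq Kt+K$ and $\rho_f(t)\geq t/K-K$.
\end{itemize}
A surjective uniform embedding is a {\em uniform homeomorphism}. A coarse or quasi-isometric embedding whose image comes within a fixed distance of every point is a {\em coarse equivalence} or a {\em quasi-isometry}, respectively.
\end{defi}

As in \cite{flr}, separable Banach spaces are coded by the standard Borel space $\mathfrak B$ of closed linear subspaces of $C([0,1])$ with the Effros--Borel structure. The relations just defined are analytic on $\mathfrak B$, and so are their versions for unit balls and spheres. Indeed, a uniform embedding of a dense subset extends by completeness, and a coarse or quasi-isometric embedding of a dense subset extends by first moving each point by at most $1$. So each relation asserts the existence of two sequences of vectors, the first of them dense, which satisfy a Borel condition.

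\section{Results}

We begin with the answer to the problem of \cite{flr}.

\begin{thm}\label{eq}
Each of the following relations between separable Banach spaces is a complete analytic equivalence relation:
\begin{enumerate}
\item uniform homeomorphism,
\item coarse equivalence, or equivalently quasi-isometry,
\item uniform homeomorphism of the unit balls, and of the unit spheres,
\item uniform biembeddability, and coarse biembeddability.
\end{enumerate}
\end{thm}

In \cite{flr} it is also shown that linear and Lipschitz embeddability are complete quasiorders. This extends in the same way.

\begin{thm}\label{qo}
Uniform embeddability, coarse embeddability, quasi-isometric embeddability, and uniform embeddability of the unit balls are complete analytic quasiorders on $\mathfrak B$.
\end{thm}

Both theorems follow from one statement, which separates a very strong linear relation from a very weak nonlinear one.

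\begin{thm}\label{main}
There are a constant $C$ and a reflexive space $\X$ with a $1$-unconditional basis having the following property. For every analytic quasiorder $R$ on a standard Borel space there is a Borel map $\xi\mapsto X_\xi$, each $X_\xi$ being spanned by a subsequence of the basis of $\X$, such that:
\begin{enumerate}
\item[(a)] If $\xi\,R\,\eta$, then $X_\xi$ is linearly isometric to a $1$-complemented subspace of $X_\eta$. If also $\eta\,R\,\xi$, then the bases of $X_\xi$ and $X_\eta$ are permutatively equivalent, so the two spaces are isomorphic.
\item[(b)] If $\xi\,R\,\eta$ fails, then every map $f\colon B_{X_\xi}\to X_\eta$ satisfies
$$
\rho_f(1/2)\leq C\mu_f(\eps)\quad\text{for all }\eps>0.
$$
In particular, $X_\xi$ does not embed coarsely into $X_\eta$, and $B_{X_\xi}$ does not embed uniformly into $X_\eta$.
\end{enumerate}
\end{thm}

Thus every analytic equivalence relation lying between isomorphism and coarse biembeddability is complete, already on reflexive spaces with an unconditional basis.

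There are consequences outside Banach space theory. Quasi-isometry of countable graphs was put forward in \cite[Section 5]{flr} as a candidate for a combinatorial complete relation. C\'uth, Doucha and Kurka \cite{cdk} suggested that being at finite Gromov--Hausdorff distance should be complete as well.

\begin{cor}\label{graphs}
Quasi-isometry between countable connected graphs is a complete analytic equivalence relation. So is the relation of being at finite Gromov--Hausdorff distance between complete separable metric spaces.
\end{cor}

We take the descriptive set theory from \cite{lr,flr}, together with the plan of building a space over a tree, which goes back to Argyros and Dodos \cite{ad}. The spaces themselves have to be different. Those of \cite{flr} are told apart by the set of $p$ for which they contain $\ell_p$, and this set is not a uniform invariant: in the examples going back to Ribe \cite{ribe2}, a sum of spaces $\ell_{p_n}$ with $p_n\to p$ absorbs $\ell_p$ up to uniform homeomorphism \cite[Chapter 10]{bl}. We attach to the nodes of the tree spaces $F_m$ of the form $\ell_\infty^{n}(\ell_{q})$, with very rapidly growing $n$ and $q$. The proof then has two parts. In Section \ref{support} we show that $F_m$ cannot be imitated by the other spaces $F_{m'}$, even at a fixed resolution. In Section \ref{concentration} we show that a map cannot make use of the deep nodes of a well-founded tree.

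Several tools have well-known ancestors. Lemma \ref{blocks} is a form of the argument used by Kalton and Randrianarivony \cite{kr} and by Baudier, Lancien and Schlumprecht \cite{bls} for concentration on Hamming graphs. Inequalities like the one in (b) occur in Kalton's work on interlacing graphs \cite{kalton}. Support preserving maps between spheres were used by Odell and Schlumprecht \cite{os}. Braga, Gartland, Lancien, Motakis, Perneck\'a and Schlumprecht \cite{bglmps} showed that such maps from the spheres of $\ell_\infty^k$ to those of $\ell_1^k$ are never equi-uniformly continuous, and Proposition \ref{types} is an obstruction of the same kind. The use of expanders against maps into Hilbert space is Gromov's.

\section{The completeness method}

Let $\mathsf T=(2\times\om)^{<\om}$. Its elements are written $t=(u,s)$, where $u\in2^{<\om}$ and $s\in\om^{<\om}$ have the same length $|t|$. A non-empty subtree $S\subseteq\mathsf T$ is {\em normal} if $(u,s)\in S$ and $s\leq s'$ coordinatewise imply $(u,s')\in S$. We put
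$$
A(S)=\{\alpha\in2^\om:\exists\beta\in\om^\om\ \forall n\ (\alpha|_n,\beta|_n)\in S\},
$$
and write $S\leq T$ if there is $\beta\in\om^\om$ with $(u,s+\beta|_{|s|})\in T$ for all $(u,s)\in S$. The following consequence of the representation theorem of Louveau and Rosendal \cite{lr} is the only result of descriptive set theory that we need.

\begin{thm}[{\cite[Theorem 10(i)]{flr}}]\label{pairs}
For every analytic quasiorder $R$ on a standard Borel space there is a Borel map $\xi\mapsto S_\xi$ into the normal trees such that $S_\xi\leq S_\eta$ whenever $\xi\,R\,\eta$, and $A(S_\xi)\not\subseteq A(S_\eta)$ otherwise.
\end{thm}

\section{A tree basis}

Finite connected regular graphs of any prescribed degree $\geq2$ and arbitrarily large girth exist \cite{es}. By recursion on $m\geq2$, define
$$
q_m=2+\sum_{2\leq m'<m}\big(q_{m'}+|J_{m'}|\big),\qquad L_m=m^{q_m},\qquad d_m=m^mL_m,
$$
choose a finite connected $d_m$-regular graph $G_m$ of girth greater than $2m$, with vertex set $V_m$, and put $J_m=V_m\times\{1,\ldots,L_m\}$. Let $F_m$ be the completion of $c_{00}(J_m\times\om)$ under
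$$
\norm y=\max_{a\in V_m}\Big(\sum_{i\leq L_m}\sum_{\ell\in\om}|y(a,i,\ell)|^{q_m}\Big)^{1/q_m}.
$$
This space is isomorphic to $\ell_{q_m}$, and its unit vectors form a $1$-unconditional basis.

\begin{lemma}\label{F}
Let $y=y^1+\dots+y^n$ be a sum of disjointly supported vectors of $F_m$.
\begin{enumerate}
\item If $n\leq\sum_{m'<m}|J_{m'}|$, then $\norm y\leq2\max_i\norm{y^i}$.
\item If $m'>m$, then $\norm{y^i}>\norm y/m'$ for at most $L_{m'}$ indices $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
From the definition of the norm,
$$
\norm y^{q_m}\leq\sum_i\norm{y^i}^{q_m}\leq|V_m|\,\norm y^{q_m}.
$$
The first inequality gives (1), since $n^{1/q_m}\leq q_m^{1/q_m}\leq2$. By the second, the number of indices in (2) is at most $|V_m|(m')^{q_m}\leq(m')^{|J_m|+q_m}\leq L_{m'}$.
\end{proof}

Next consider the forest $\mathsf F=\{2,3,\ldots\}\times\mathsf T$, in which $(r,t)\preceq(r',t')$ means that $r=r'$ and $t\subseteq t'$. For a node $\tau$, let $\suc(\tau)$ be the set of its immediate successors and let $K_\tau=\{\tau':\tau\preceq\tau'\}$ be its cone. For $z\in c_{00}(\mathsf F)$ and $\tau=(r,t)$, put $N_\tau(z)=0$ if $z$ vanishes on $K_\tau$. For the finitely many other nodes define, by recursion towards the roots,
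\begin{equation}\label{rec}
N_\tau(z)=\Big(|z_\tau|^r+\Big(\sum_{\tau'\in\suc(\tau)}N_{\tau'}(z)^2\Big)^{r/2}\Big)^{1/r}.
\end{equation}
Let $Z$ be the completion of $c_{00}(\mathsf F)$ under $\norm z=\big(\sum_rN_{(r,\emptyset)}(z)^2\big)^{1/2}$. The unit vectors form a normalised $1$-unconditional basis of $Z$.

\begin{lemma}\label{Z}
The space $Z$ is reflexive, and the following hold for $z\in Z$.
\begin{enumerate}
\item If $z$ is supported on a chain in $\{r\}\times\mathsf T$, then $\norm z=(\sum_\tau|z_\tau|^r)^{1/r}$.
\item If $\A\subseteq\mathsf F$ is an antichain and $z$ is supported on $\bigcup_{\tau\in\A}K_\tau$, then $\norm z^2=\sum_{\tau\in\A}\norm{z\one_{K_\tau}}^2$.
\item Suppose that $z$ is supported on $\{2,\ldots,p\}\times\mathsf T$, and that each node belongs to at most $L$ of the sets $\mathcal E_1,\ldots,\mathcal E_n\subseteq\mathsf F$. Then $\sum_i\norm{z\one_{\mathcal E_i}}^p\leq L\norm z^p$.
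\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $z$ has finite support. Item (1) is immediate from \eqref{rec}. At a node where $z$ vanishes, \eqref{rec} reads $N_\tau(z)^2=\sum_{\tau'\in\suc(\tau)}N_{\tau'}(z)^2$. This gives $\norm{z\one_{K_\tau}}=N_\tau(z)$, and then (2).

For (3), recall Minkowski's inequality
$$
\big\|\big(\norm{(x_{ij})_j}_s\big)_i\big\|_p\leq\big\|\big(\norm{(x_{ij})_i}_p\big)_j\big\|_s\qquad(1\leq s\leq p).
$$
Applied to \eqref{rec} with $s=r$ and $s=2$, it shows by induction towards the roots that $\sum_iN_\tau(z\one_{\mathcal E_i})^p\leq LN_\tau(z)^p$. One more application with $s=2$ gives (3).

A similar induction, using that $\ell_r$ is $2$-convex, gives $\norm{\sum_iz^i}^2\leq\sum_i\norm{z^i}^2$ for disjointly supported $z^i$. So the part of the basis indexed by $\{r\}\times\mathsf T$ has an upper $2$-estimate and, by (3), a lower $r$-estimate. It is therefore shrinking and boundedly complete, and $Z$ is an $\ell_2$-sum of reflexive spaces.
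\end{proof}

Fix a bijection $\iota\colon2^{<\om}\to\{2,3,\ldots\}$, and call $m(\tau)=\iota(u)$ the {\em type} of the node $\tau=(r,(u,s))$.

\begin{defi}
Let $\X$ be the space of all $y=(y_\tau)_{\tau\in\mathsf F}$ with $y_\tau\in F_{m(\tau)}$ and $(\norm{y_\tau})_\tau\in Z$, normed by $\norm y=\norm{(\norm{y_\tau})_\tau}_Z$. For a subtree $S\subseteq\mathsf T$, let $X_S$ be the subspace of those $y$ for which $y_{(r,t)}=0$ whenever $t\notin S$.
\end{defi}

As $Z$ and all the $F_m$ are reflexive, so is $\X$. It has a $1$-unconditional basis $e(\tau,a,i,\ell)$, where $\tau\in\mathsf F$, $(a,i)\in J_{m(\tau)}$ and $\ell\in\om$, and each $X_S$ is spanned by a part of this basis. A set $E$ of indices of the basis is identified with the corresponding projection, which has norm at most $1$. We write $P_\tau$ for the projection onto the coordinates whose node lies in $K_\tau$, and $P_\A=\sum_{\tau\in\A}P_\tau$ for an antichain $\A$. By Lemma \ref{Z}(2),
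\begin{equation}\label{antichain}
\norm{P_\A y}^2=\sum_{\tau\in\A}\norm{P_\tau y}^2.
\end{equation}

\begin{lemma}\label{positive}
If $S\leq T$, then there is a linear isometry of $X_S$ into $X_T$ which sends basis vectors to basis vectors.
\end{lemma}

\begin{proof}
Let $\beta$ witness $S\leq T$ and put $\phi(u,s)=(u,s+\beta|_{|s|})$. This is an isomorphism of $S$ onto a subtree of $T$, and it preserves the first coordinate. Hence $(r,t)\mapsto(r,\phi(t))$ preserves both the types and the recursion \eqref{rec}. So $e((r,t),a,i,\ell)\mapsto e((r,\phi(t)),a,i,\ell)$ extends to an isometry.
\end{proof}

\section{Support preserving maps}\label{support}

For $b\in V_m$, define the {\em tent} $g_b\colon V_m\to[0,1]$ by
$$
g_b(a)=\max\{0,1-d(a,b)/m\}.
$$
For adjacent $b,b'\in V_m$, put
$$
D(b,b')=\{a\in V_m:d(a,b')<d(a,b)\leq m\}.
$$

\begin{lemma}\label{girth}
For fixed $b$, the sets $D(b,b')$, $b'\sim b$, are pairwise disjoint. If $b\sim b'$, then $D(b,b')$ and $D(b',b)$ are disjoint and together cover the support of $g_b$.
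\end{lemma}

\begin{proof}
A point in two of the sets $D(b,b')$ would be joined to $b$ by two different paths of length at most $m$, contrary to the girth condition. The sets $D(b,b')$ and $D(b',b)$ are disjoint by definition. If $d(a,b)<m$, then $d(a,b')\leq m$. Moreover $d(a,b')\neq d(a,b)$, since otherwise there would be an odd cycle of length less than $2m$. So $a$ lies in one of the two sets.
\end{proof}

Let $m_1,\ldots,m_M$ be distinct types. We associate with them the set
$$
J=\{(w,a,i):1\leq w\leq M,\ (a,i)\in J_{m_w}\}
$$
and the product $\mathbf V=\prod_wV_{m_w}$. For $\bb,\bb'\in\mathbf V$, write $\bb\sim\bb'$ if $b_w\sim b'_w$ for every $w$. A {\em transversal} is a set $I\subseteq J$ which contains exactly one triple $(w,a,i)$ for each $w$ and each $a\in V_{m_w}$. Given pairwise disjoint sets $(E_j)_{j\in J}$ of indices of the basis of $\X$, we put $E_I=\bigcup_{j\in I}E_j$ for any $I\subseteq J$.

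\begin{prop}\label{types}
Let $m_1,\ldots,m_M\geq p\geq2$ be distinct, and let $\Y$ be the subspace of $\X$ carried by the nodes $\tau=(r,t)$ with $r\leq p$ and $m(\tau)\notin\{m_1,\ldots,m_M\}$. Let $(E_j)_{j\in J}$ be pairwise disjoint, and suppose that $U\colon\mathbf V\to\Y$ is bounded by $\Gamma$ and satisfies
\begin{enumerate}
\item[(i)] $U(\bb)$ is supported on the union of the $E_{(w,a,i)}$ with $g_{b_w}(a)\neq0$,
\item[(ii)] $\norm{U(\bb)-U(\bb')}\leq\kappa$ whenever $\bb\sim\bb'$,
\item[(iii)] $\norm{E_IU(\bb)}\leq\kappa$ for every $\bb$ and every transversal $I$.
\end{enumerate}
Then
$$
\avg_{\bb}\norm{U(\bb)}\leq9\kappa+4\Gamma\sum_w\frac1{m_w}.
$$
\end{prop}

\begin{proof}
For $\bb\sim\bb'$, let $D(\bb,\bb')$ be the set of $(w,a,i)\in J$ with $a\in D(b_w,b'_w)$. By (i) and Lemma \ref{girth},
$$
U(\bb)=E_{D(\bb,\bb')}U(\bb)+E_{D(\bb',\bb)}U(\bb')+E_{D(\bb',\bb)}\big(U(\bb)-U(\bb')\big).
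$$
Average the norms over all ordered adjacent pairs. As the graphs are regular, (ii) gives
$$
\avg_\bb\norm{U(\bb)}\leq\kappa+2\avg_\bb\;\avg_{\bb'\sim\bb}\norm{E_{D(\bb,\bb')}U(\bb)}.
$$
So it is enough to fix $\bb$, put $y=U(\bb)$, and prove that
\begin{equation}\label{goal}
\avg_{\bb'\sim\bb}\norm{E_{D(\bb,\bb')}y}\leq4\kappa+2\Gamma\sum_w\frac1{m_w}.
\end{equation}

For each node $\tau$ and each $j\in J$, let
$$
z_\tau=\norm{y_\tau},\qquad\nu_{\tau,j}=\norm{(E_jy)_\tau},\qquad\theta_\tau=\avg_I\;\max_{j\in I}\nu_{\tau,j},
$$
where $I$ runs over all transversals. Since $\max_{j\in I}\nu_{\tau,j}\leq\norm{(E_Iy)_\tau}$, condition (iii) and the triangle inequality in $Z$ give $\norm\theta_Z\leq\kappa$.

We claim that, for each $\tau$ and $w$, the set
$$
B=\{(a,i)\in J_{m_w}:\nu_{\tau,(w,a,i)}>2\theta_\tau\}
$$
has fewer than $L_{m_w}$ elements. A random transversal chooses its indices $i$ independently and uniformly, so it misses $\{w\}\times B$ with probability at most $\exp(-|B|/L_{m_w})$. If $|B|\geq L_{m_w}$, then $\max_{j\in I}\nu_{\tau,j}>2\theta_\tau$ with probability greater than $1/2$. This contradicts the definition of $\theta_\tau$.

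For each $w$ and each neighbour $b'$ of $b_w$, let $D_w(b')$ be the set of $(w,a,i)\in J$ with $a\in D(b_w,b')$. Let $\mathcal E_w(b')$ be the set of nodes $\tau$ such that either
\begin{itemize}
\item $m(\tau)>m_w$ and $\nu_{\tau,j}>2\theta_\tau$ for some $j\in D_w(b')$, or
\item $m(\tau)<m_w$ and $\norm{(E_{D_w(b')}y)_\tau}>z_\tau/m_w$.
\end{itemize}
For fixed $w$, the sets $D_w(b')$ are pairwise disjoint. Hence each node belongs to at most $L_{m_w}$ of the $d_{m_w}$ sets $\mathcal E_w(b')$, by the claim in the first case and by Lemma \ref{F}(2) in the second. Lemma \ref{Z}(3) and H\"older's inequality now give
\begin{equation}\label{exceptional}
\avg_{b'\sim b_w}\norm{z\one_{\mathcal E_w(b')}}_Z\leq\Big(\frac{L_{m_w}}{d_{m_w}}\Big)^{1/p}\Gamma=m_w^{-m_w/p}\,\Gamma\leq\frac\Gamma{m_w}.
\end{equation}

Finally, fix $\bb'\sim\bb$ and a node $\tau$ with $y_\tau\neq0$, so that $m(\tau)\neq m_w$ for all $w$. We split
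$$
(E_{D(\bb,\bb')}y)_\tau=\sum_w(E_{D_w(b'_w)}y)_\tau
$$
into three groups of terms. If $\tau\in\mathcal E_w(b'_w)$, the $w$th term has norm at most $z_\tau$. If $\tau\notin\mathcal E_w(b'_w)$ and $m_w>m(\tau)$, it has norm at most $z_\tau/m_w$. The remaining terms add up to a sum of at most $\sum_{m'<m(\tau)}|J_{m'}|$ disjointly supported vectors $(E_jy)_\tau$, each of norm at most $2\theta_\tau$. By Lemma \ref{F}(1), this sum has norm at most $4\theta_\tau$. Therefore
$$
\norm{(E_{D(\bb,\bb')}y)_\tau}\leq4\theta_\tau+\sum_w\Big(\frac1{m_w}+\one_{\mathcal E_w(b'_w)}(\tau)\Big)z_\tau.
$$
Taking norms in $Z$, averaging over $\bb'$ and using \eqref{exceptional}, we obtain \eqref{goal}.
\end{proof}

The next lemma will produce such maps $U$ from an arbitrary bounded map. Fix a non-principal ultrafilter $\U$ on $\om$. All limits over an integer variable written as $\lim_n$ are taken along $\U$, and limits of vectors are weak limits. For $\bl=(\ell_1,\ldots,\ell_N)\in\om^N$, we write $\lim_{\bl}$ for $\lim_{\ell_1}\cdots\lim_{\ell_N}$. This is the limit along an ultrafilter on $\om^N$, whose members we call {\em large}.

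\begin{lemma}\label{blocks}
Let $\Y$ be spanned by a part of the basis of $\X$, and let $\mathcal C\subseteq\R^N$ be finite. For $c\in\mathcal C$, let $\Phi_c\colon\om^N\to\Y$ be a bounded map which does not depend on $\ell_j$ when $c_j=0$, and put $\Phi_c^0=\lim_{\bl}\Phi_c(\bl)$. Let $\delta>0$. Then, for every $\bl$ in a large set, there are pairwise disjoint sets $E_1,\ldots,E_N$ and vectors $U_c\in\Y$ such that $U_c$ is supported on $\bigcup_{c_j\neq0}E_j$ and
$$
\norm{\Phi_c(\bl)-\Phi_c^0-U_c}\leq\delta\qquad(c\in\mathcal C).
$$
\end{lemma}

\begin{proof}
Put $\Phi_c^j(\ell_1,\ldots,\ell_j)=\lim_{\ell_{j+1}}\cdots\lim_{\ell_N}\Phi_c(\bl)$ and $\Delta_c^j=\Phi_c^j-\Phi_c^{j-1}$. These limits exist by reflexivity. We have $\lim_{\ell_j}\Delta^j_c=0$, and $\Delta_c^j=0$ when $c_j=0$.

Suppose that $\ell_1,\ldots,\ell_{j-1}$ and finite sets $E_1,\ldots,E_{j-1}$ have been chosen. For $\U$-almost every $\ell_j$, the projection of each $\Delta_c^j$ onto $E_1\cup\dots\cup E_{j-1}$ has norm less than $\delta/2N$. For such an $\ell_j$, choose a finite set $E_j$, disjoint from the earlier ones, with $\norm{\Delta_c^j-E_j\Delta_c^j}\leq\delta/N$ for all $c\in\mathcal C$. Since $\Phi_c(\bl)-\Phi_c^0=\sum_j\Delta^j_c$, the vectors $U_c=\sum_jE_j\Delta_c^j$ are as required.
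\end{proof}

\section{Concentration over well-founded trees}\label{concentration}

We use the existence of expanders in the following standard form \cite{hlw}. There are a constant $\gamma$ and arbitrarily large finite connected $3$-regular graphs $H$ such that every family $(\xi_v)_{v\in H}$ in a Hilbert space satisfies
\begin{equation}\label{poincare}
\avg_{v,v'\in H}\norm{\xi_v-\xi_{v'}}^2\leq\gamma^2\max_{v\sim v'}\norm{\xi_v-\xi_{v'}}^2.
\end{equation}

Throughout this section, $S$ and $T$ are subtrees of $\mathsf T$ and $\alpha\in A(S)\setminus A(T)$. Choose $\beta$ with $t_n=(\alpha|_n,\beta|_n)\in S$ for all $n$. We also fix a map $f\colon B_{X_S}\to X_T$ and a number $\eps>0$ with
$$
\mu:=\mu_f(\eps)<\infty.
$$
As the ball is convex and bounded, $f$ is bounded, say by $\Gamma$.

Take an integer $k\geq1/\eps$ and a graph $H$ as in \eqref{poincare}, with vertex set $\{1,\ldots,M\}$. We take $M$ so large that every ball of radius $2k$ contains at most half of the vertices. For $v,w\in H$, put
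$$
h_v(w)=\max\{0,1-d(v,w)/k\}.
$$

We now describe the vectors on which $f$ will be tested. Given $\bn=(n_1<\dots<n_M)$, let $\tau_w=(M,t_{n_w})$. These nodes form a chain, and their types $m_w=\iota(\alpha|_{n_w})$ are distinct. Let $J$ and $\mathbf V$ be associated with these types as in Section \ref{support}. For $c\in\R^J$ and $\bl\in\om^J$, put
$$
x(c,\bl)=\sum_{j=(w,a,i)\in J}c_j\,e(\tau_w,a,i,\ell_j)\in X_S.
$$
By Lemma \ref{Z}(1) and the inequality $M^{1/M}\leq2$,
\begin{equation}\label{size}
\norm c\leq\norm{x(c,\bl)}\leq2\norm c,\quad\text{where }
\norm c:=\max_{w,a}\Big(\sum_i|c_{(w,a,i)}|^{q_{m_w}}\Big)^{1/q_{m_w}}.
\end{equation}
For $v\in H$ and $\bb\in\mathbf V$, define $c^{v,\bb}\in\R^J$ and the {\em test vector} $x_v=x_v(\bn,\bb,\bl)$ by
$$
c^{v,\bb}_{(w,a,i)}=\frac{h_v(w)\,g_{b_w}(a)}{2m_w},\qquad x_v=x(c^{v,\bb},\bl).
$$
Since $L_m^{1/q_m}=m$, we have $\norm{c^{v,\bb}}=1/2$, and so $1/2\leq\norm{x_v}\leq1$. Similarly,
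\begin{equation}\label{outer}
\norm{c^{v,\bb}-c^{v',\bb}}\leq\frac1{2k}\quad\text{if }v\sim v',
\end{equation}
while, if $\bb\sim\bb'$ and $I$ is a transversal,
\begin{equation}\label{inner}
\norm{c^{v,\bb}-c^{v,\bb'}}\leq\max_w\frac1{2m_w},\qquad\norm{c^{v,\bb}\one_I}\leq\max_w\frac1{2m_w}.
\end{equation}

Fix a linear order on each $J_m$, and order $J$ lexicographically. For a bounded function $\psi$ of $(\bn,\bb,\bl)$, with real values or with values in a Hilbert space, define
$$
\E\psi=\lim_{n_1}\cdots\lim_{n_M}\;\avg_{\bb}\;\lim_{\bl}\psi(\bn,\bb,\bl).
$$
On real functions $\E$ is linear and positive, with $\E1=1$. On vector-valued functions it commutes with bounded linear functionals, so $\norm{\E\psi}\leq\E\norm\psi$.

Say that the variables $n_w$, $b_w$ and $\ell_{(w,a,i)}$ {\em belong to} $w$. If $\psi$ and $\psi'$ are determined by the variables belonging to two disjoint subsets of $H$, then
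\begin{equation}\label{independence}
\E\langle\psi,\psi'\rangle=\langle\E\psi,\E\psi'\rangle.
\end{equation}
To see this, carry out the limits and averages defining $\E$ one variable at a time, from the inside out. At each step at most one of the two factors depends on the variable concerned, so the operation passes inside the inner product. Note that $x_v$ is determined by the variables belonging to the support of $h_v$.

For $v\in H$ and $\tau\in\mathsf F$, put $\lambda_v(\tau)=\E\norm{P_\tau f(x_v)}$.

\begin{lemma}\label{variance}
For every antichain $\A\subseteq\mathsf F$,
$$
\avg_v\E\norm{P_\A f(x_v)}^2\leq\gamma^2\mu^2+\avg_v\sum_{\tau\in\A}\lambda_v(\tau)^2.
$$
\end{lemma}

\begin{proof}
Let $\Lambda_v=(\norm{P_\tau f(x_v)})_{\tau\in\A}$. By \eqref{antichain}, this is a vector of $\ell_2(\A)$ of norm $\norm{P_\A f(x_v)}$, and $\norm{\Lambda_v-\Lambda_{v'}}\leq\norm{f(x_v)-f(x_{v'})}$. For adjacent $v,v'$ the last quantity is at most $\mu$, by \eqref{size} and \eqref{outer}. Hence, by \eqref{poincare},
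$$
\avg_{v,v'}\E\norm{\Lambda_v-\Lambda_{v'}}^2\leq\gamma^2\mu^2.
$$
We have $\E\Lambda_v=(\lambda_v(\tau))_{\tau\in\A}$. Put $\sigma_v=\E\norm{\Lambda_v}^2-\norm{\E\Lambda_v}^2\geq0$. If $d(v,v')>2k$, then $h_v$ and $h_{v'}$ have disjoint supports, and \eqref{independence} gives
$$
\E\norm{\Lambda_v-\Lambda_{v'}}^2=\sigma_v+\sigma_{v'}+\norm{\E\Lambda_v-\E\Lambda_{v'}}^2\geq\sigma_v+\sigma_{v'}.
$$
For each $v$ this applies to at least half of the $v'$. So $\avg_v\sigma_v\leq\gamma^2\mu^2$, which is the assertion.
\end{proof}

The hypothesis $\alpha\notin A(T)$ says that the tree
$$
W=\{(u,s)\in T:u\subseteq\alpha\}
$$
has no infinite branch. It is used only in the next proof. For $p\geq2$ and $n\in\om$, consider the antichain
$$
\A(p,n)=\{(r,\emptyset):r>p\}\cup\{(r,t):r\leq p,\ t\in W,\ |t|=n\}.
$$

\begin{prop}\label{location}
For every $\delta>0$ there are $p$ and $n_0$ such that
$$
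\avg_v\E\norm{P_{\A(p,n_0)}f(x_v)}\leq\gamma\mu+\delta.
$$
\end{prop}

\begin{proof}
Apply the inequality $\norm{\E\Lambda_v}\leq\E\norm{\Lambda_v}$, with $\Lambda_v$ as in the last proof, to the antichain of all roots and to the antichain $\suc(\tau)$. This gives
\begin{equation}\label{flow}
\sum_r\lambda_v(r,\emptyset)^2\leq\Gamma^2,\qquad\sum_{\tau'\in\suc(\tau)}\lambda_v(\tau')^2\leq\lambda_v(\tau)^2.
\end{equation}
Choose $p$ with $\sum_{r>p}\lambda_v(r,\emptyset)^2\leq\delta^2/2$ for each of the finitely many $v$.

Now fix $v$ and $r\leq p$. For $t\in W$ and $n\geq|t|$, let $\varphi_n(t)$ be the sum of $\lambda_v(r,t')^2$ over all $t'\in W$ of length $n$ that extend $t$. By \eqref{flow}, $\varphi_n(t)$ decreases with $n$ to a limit $\varphi(t)$. If $n>|t|$, then $\varphi_n(t)=\sum_{t'}\varphi_n(t')$, where $t'$ runs over the immediate successors of $t$ in $W$. The terms are dominated by the summable family $\lambda_v(r,t')^2$, so $\varphi(t)=\sum_{t'}\varphi(t')$. Thus every node at which $\varphi$ is positive has an immediate successor in $W$ at which $\varphi$ is positive. Since $W$ has no infinite branch, $\varphi(\emptyset)=0$.

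There are finitely many pairs $(v,r)$ with $r\leq p$. So, for $n_0$ large enough, $\sum_{\tau\in\A(p,n_0)}\lambda_v(\tau)^2\leq\delta^2$ for all $v$. Lemma \ref{variance} and the Cauchy--Schwarz inequality finish the proof.
\end{proof}

\section{Uniform homeomorphism and coarse equivalence of separable Banach spaces}

The two preceding sections combine to give the required obstruction.

\begin{thm}\label{collapse}
Let $S,T\subseteq\mathsf T$ be trees with $A(S)\not\subseteq A(T)$. Then, for every map $f\colon B_{X_S}\to X_T$ and every $\eps>0$,
$$
\rho_f(1/2)\leq(36+2\gamma)\,\mu_f(\eps).
$$
\end{thm}

\begin{proof}
We may assume that $\mu=\mu_f(\eps)$ is finite, and we keep the notation of Section \ref{concentration}. Let $\delta>0$, take $p$ and $n_0$ from Proposition \ref{location}, and put $Q=\mathrm{Id}-P_{\A(p,n_0)}$. Let
$$
y_v=y_v(\bn,\bb)=\lim_{\bl}Qf(x_v(\bn,\bb,\bl)).
$$
We first show that, for each $v\in H$,
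\begin{equation}\label{letters}
\E\norm{Qf(x_v)-y_v}\leq18\mu.
\end{equation}

Fix $\bn$ such that $n_1\geq n_0$ and $m_w\geq\max\{p,k\}$ for all $w$. A node $(r,t)$ with $t\in T$ and of type $m_w$ has $t=(\alpha|_{n_w},s)$ for some $s$, so $t|_{n_0}\in W$. Consequently $Q$ annihilates the coordinates at such nodes. It also annihilates those at nodes with $r>p$. Hence $Qf$ takes its values in the space $\Y$ of Proposition \ref{types}.

Let $\mathcal C$ consist of all the vectors $c^{v,\bb}$ and $c^{v,\bb}\one_{J\setminus I}$, where $\bb\in\mathbf V$ and $I$ is a transversal. Apply Lemma \ref{blocks} to the maps $\Phi_c(\bl)=Qf(x(c,\bl))$, $c\in\mathcal C$, with an error $\delta'>0$. Take $\bl$ in the resulting large set, with the corresponding $E_j$ and $U_c$. Then $\norm{U_c}\leq2\Gamma+\delta'$.

If $c,c'\in\mathcal C$ and $\norm{c-c'}\leq1/2k$, then $\norm{\Phi_c-\Phi_{c'}}\leq\mu$ at every point, by \eqref{size}. So $\norm{\Phi^0_c-\Phi^0_{c'}}\leq\mu$ as well, and
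$$
\norm{U_c-U_{c'}}\leq\kappa:=2\mu+2\delta'.
$$
Put $U(\bb)=U_{c^{v,\bb}}$. This map satisfies condition (i) of Proposition \ref{types} by Lemma \ref{blocks}, and condition (ii) by \eqref{inner}. For (iii), let $c=c^{v,\bb}$ and $c'=c\one_{J\setminus I}$. Then $E_IU_{c'}=0$, so by \eqref{inner} again
$$
\norm{E_IU(\bb)}=\norm{E_I(U_c-U_{c'})}\leq\kappa.
$$
Proposition \ref{types} therefore shows that, for a large set of $\bl$,
$$
\avg_\bb\norm{Qf(x_v)-y_v}\leq\delta'+9(2\mu+2\delta')+4(2\Gamma+\delta')\sum_w\frac1{m_w}.
$$
Take the limit in $\bl$ and let $\delta'\to0$, to get
$$
\avg_\bb\;\lim_{\bl}\norm{Qf(x_v)-y_v}\leq18\mu+8\Gamma\sum_w\frac1{m_w}.
$$
As $\iota$ is injective, $m_w$ tends to infinity with $n_w$. Taking the limits in $n_M,\ldots,n_1$ gives \eqref{letters}.

By \eqref{letters} and Proposition \ref{location},
$$
\avg_v\E\norm{f(x_v)-y_v}\leq(18+\gamma)\mu+\delta.
$$
So there are $v$, $\bn$ and $\bb$ such that
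$$
\norm{f(x_v(\bn,\bb,\bl))-y_v(\bn,\bb)}<(18+\gamma)\mu+2\delta
$$
for a large set of $\bl$. Since $\U$ is non-principal, this set contains two elements $\bl,\bl'$ with $\ell_j\neq\ell'_j$ for all $j\in J$. The test vectors $x_v(\bn,\bb,\bl)$ and $x_v(\bn,\bb,\bl')$ then have disjoint supports and norms at least $1/2$, so they are at distance at least $1/2$. Their images are at distance less than $(36+2\gamma)\mu+4\delta$. As $\delta$ was arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $C=36+2\gamma$. Given $R$, take $\xi\mapsto S_\xi$ from Theorem \ref{pairs} and put $X_\xi=X_{S_\xi}$. We view $\X$ as a subspace of $C([0,1])$. An open set meets $X_S$ exactly when it contains a finitely supported vector of $X_S$, and this is an open condition on $S$. So $\xi\mapsto X_\xi$ is a Borel map into $\mathfrak B$.

If $\xi\,R\,\eta$, then Lemma \ref{positive} maps the basis of $X_\xi$ isometrically onto a part of the basis of $X_\eta$, and the span of this part is $1$-complemented. If also $\eta\,R\,\xi$, then each of the two unconditional bases is equivalent, after reordering, to a part of the other. By the Schr\"oder--Bernstein argument, as observed by Mityagin (see \cite[Section 7]{flr}), they are permutatively equivalent. This proves (a).

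The inequality in (b) is Theorem \ref{collapse}. Letting $\eps\to0$, we see that $f$ cannot be a uniform embedding. Finally, given any map $F\colon X_\xi\to X_\eta$ and $\lambda>0$, apply the inequality to $f(x)=F(\lambda x)$ with $\eps=1/\lambda$. We obtain $\rho_F(\lambda/2)\leq C\mu_F(1)$ for all $\lambda$, so $F$ is not a coarse embedding.
\end{proof}

\begin{proof}[Proof of Theorems \ref{eq} and \ref{qo}]
All the relations are analytic. Each quasiorder in Theorem \ref{qo} follows from the existence of a linear isometric embedding. Each relation in Theorem \ref{eq} follows from the existence of an isomorphism $\Theta$; for balls and spheres, use $x\mapsto\norm x\Theta x/\norm{\Theta x}$.

Conversely, if $X$ is related to $Y$ in any of these senses, then $X$ embeds coarsely into $Y$ or $B_X$ embeds uniformly into $Y$. For spheres this is because a uniform homeomorphism between them extends radially to one between the balls. So the map given by Theorem \ref{main} reduces a given analytic quasiorder to every relation in Theorem \ref{qo}, and a given analytic equivalence relation to every relation in Theorem \ref{eq}.
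\end{proof}

\begin{proof}[Proof of Corollary \ref{graphs}]
We code graphs and metric spaces by graphs and metrics on $\om$. Both relations are then analytic; for the second, see \cite{cdk}. Let $R$ be an analytic equivalence relation, with $X_\xi$ as in Theorem \ref{main}. The set $Y_\xi$ of finite rational combinations of the basis of $X_\xi$ can be enumerated in a Borel manner.

Join $x,y\in Y_\xi$ by an edge when $0<\norm{x-y}\leq1$. Subdividing segments shows that the path metric of this graph is $\lceil\norm{x-y}\rceil$. So the graph is connected and quasi-isometric to $X_\xi$, and the first assertion follows from Theorem \ref{main}.

For the second, give $X_\xi$ the complete metric $\log(1+\norm{x-y})$, coded by its restriction to $Y_\xi$. An isomorphism changes these distances by a bounded amount, so $R$-related points yield spaces at finite Gromov--Hausdorff distance. Conversely, if this distance is finite, some map $X_\xi\to X_\eta$ changes the new distances by a bounded amount. Such a map is a coarse embedding for the norms, and so $\xi\,R\,\eta$.
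\end{proof}

The space $\X$ contains $\ell_\infty^n$ for every $n$, so it is not superreflexive. In Theorem \ref{main} this cannot be avoided. Indeed, Odell and Schlumprecht \cite{os} proved that if an infinite-dimensional space with an unconditional basis does not contain the spaces $\ell_\infty^n$ uniformly, then its unit ball is uniformly homeomorphic to that of $\ell_2$. Conclusion (b) thus fails for every pair of such spaces. Their theorem says nothing about maps defined on the whole space, however, and our method does not decide the following.

\begin{prob}
Is every analytic equivalence relation Borel reducible to uniform homeomorphism by a map whose values are superreflexive spaces?
\end{prob}

\begin{thebibliography}{99}

\bibitem{ad} S. A. Argyros and P. Dodos, {\em Genericity and amalgamation of classes of Banach spaces}, Adv. Math. 209 (2007), 666--748.

\bibitem{bls} F. Baudier, G. Lancien and Th. Schlumprecht, {\em The coarse geometry of Tsirelson's space and applications}, J. Amer. Math. Soc. 31 (2018), 699--717.

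\bibitem{bl} Y. Benyamini and J. Lindenstrauss, {\em Geometric nonlinear functional analysis, Vol. 1}, Amer. Math. Soc. Colloq. Publ. 48, 2000.

\bibitem{bglmps} B. M. Braga, C. Gartland, G. Lancien, P. Motakis, E. Perneck\'a and Th. Schlumprecht, {\em On the uniform continuity of homeomorphisms between the spheres of $\ell_\infty^k$ and $\ell_1^k$}, arXiv:2512.14966.

\bibitem{cdk} M. C\'uth, M. Doucha and O. Kurka, {\em Complexity of distances: Theory of generalized analytic equivalence relations}, arXiv:1804.11164.

\bibitem{es} P. Erd\H os and H. Sachs, {\em Regul\"are Graphen gegebener Taillenweite mit minimaler Knotenzahl}, Wiss. Z. Martin-Luther-Univ. Halle-Wittenberg Math.-Natur. Reihe 12 (1963), 251--257.

\bibitem{flr} V. Ferenczi, A. Louveau and C. Rosendal, {\em The complexity of classifying separable Banach spaces up to isomorphism}, J. Lond. Math. Soc. (2) 79 (2009), 323--345. Numbering as in arXiv:math/0610289.

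\bibitem{gjs} S. Gao, S. Jackson and B. Sar\i, {\em On the complexity of the uniform homeomorphism relation between separable Banach spaces}, Trans. Amer. Math. Soc. 363 (2011), 3071--3099.

\bibitem{hlw} S. Hoory, N. Linial and A. Wigderson, {\em Expander graphs and their applications}, Bull. Amer. Math. Soc. 43 (2006), 439--561.

\bibitem{kadec} M. I. Kadec, {\em A proof of the topological equivalence of all separable infinite-dimensional Banach spaces}, Funct. Anal. Appl. 1 (1967), 53--62.

\bibitem{kalton} N. J. Kalton, {\em Coarse and uniform embeddings into reflexive spaces}, Q. J. Math. 58 (2007), 393--414.

\bibitem{kr} N. J. Kalton and N. L. Randrianarivony, {\em The coarse Lipschitz geometry of $\ell_p\oplus\ell_q$}, Math. Ann. 341 (2008), 223--237.

\bibitem{kechris} A. S. Kechris, {\em Classical descriptive set theory}, Grad. Texts in Math. 156, Springer, 1995.

\bibitem{lr} A. Louveau and C. Rosendal, {\em Complete analytic equivalence relations}, Trans. Amer. Math. Soc. 357 (2005), 4839--4866.

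\bibitem{os} E. Odell and Th. Schlumprecht, {\em The distortion problem}, Acta Math. 173 (1994), 259--281.

\bibitem{ribe1} M. Ribe, {\em On uniformly homeomorphic normed spaces}, Ark. Mat. 14 (1976), 237--244.

\bibitem{ribe2} M. Ribe, {\em Existence of separable uniformly homeomorphic nonisomorphic Banach spaces}, Israel J. Math. 48 (1984), 139--147.

\end{thebibliography}

\end{document}
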